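\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title[Strata which are not aspherical]{Strata of abelian differentials which are not aspherical}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the $K(\pi,1)$ conjecture of Kontsevich and Zorich for strata of holomorphic abelian differentials in every genus $g\geq3$.
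\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moduli space of abelian differentials on curves of genus $g$ is divided into strata $\cH(\mu)$, where the partition $\mu$ of $2g-2$ records the orders of the zeros. Strata are the phase spaces of Teichm\"uller dynamics. Their connected components were classified in \cite{KZ2}, and the next question is what homotopy types these components have. In 1997, Kontsevich and Zorich \cite{KZ1} conjectured that each component is an orbifold $K(\pi,1)$, for a group commensurable with a mapping class group. We are concerned with the first part of this prediction: that every component is \emph{aspherical}, meaning that its orbifold universal cover is contractible.

Hyperelliptic components are aspherical, because up to finite covers they are $\C^*$-bundles over moduli spaces of pointed spheres. Looijenga and Mondello \cite{LM} confirmed asphericity for $\cH^{\mathrm{odd}}(4)$ and $\cH(3,1)$ by means of the root systems $E_6$ and $E_7$, and Giannini treated $\cH^{\mathrm{even}}(6)$ by means of $E_8$. In the other direction, Chen, Huang, Qiu and Yu \cite{CHQY} recently found non-aspherical strata in genus one. A differential with a zero on a curve of genus one must have poles, and to our knowledge the original conjecture, on holomorphic abelian differentials, has remained open. We show that it is false.

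Our first theorem concerns the principal strata, which consist of the holomorphic abelian or quadratic differentials with simple zeros.

\begin{theorem}\label{thm A}
For every $g\geq3$, neither $\cH(1^{2g-2})$ nor $\cQ(1^{4g-4})$ is aspherical.
\end{theorem}

The idea comes from Ni's work \cite{Ni} on gentle algebras. There an involution of one algebra is carried along mutations to all of its tilting modules, following Dugas \cite{Dug}. The vertices of an invariant string then cancel in pairs, so that modulo $2$ only the fixed middle vertex remains. We apply the same two moves to the universal cover of a stratum, and the proof has three steps. First, an involution of one curve is carried along paths to an involution of the whole universal cover. Second, the cells which it moves cancel in pairs; the precise form of this cancellation is Smith's classical theorem, by which the fixed locus is acyclic modulo $2$ if the universal cover is contractible. Third, we choose an involution with quotient of genus one, and find homology modulo $2$ in its fixed locus.

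The third step is a homological form of the genus one phenomenon of \cite{CHQY}. It would not be enough to know that the fixed locus is not aspherical, since fixed loci in contractible manifolds need not be aspherical.

The method reaches many other strata. Call $\mu$ \emph{balanced} if each odd part occurs an even number of times. For example, every partition into even parts is balanced.

\begin{theorem}\label{thm B}
Let $\mu$ be a balanced partition of $2g-2$.
\begin{enumerate}
\item If $g\geq4$, then $\cH(\mu)$ has a component which is not aspherical.
\item If $g\geq11$, or if $g\geq7$ and $\mu=(2g-2)$, then a component of $\cH(\mu)$ is aspherical if and only if it is hyperelliptic.
\end{enumerate}
\end{theorem}

Genus $3$ is the smallest in which the conjecture can fail, because both strata of abelian differentials in genus $2$ are hyperelliptic.

Section 2 constructs a family of symmetric abelian differentials. Section 3 proves a criterion for non-asphericity. Section 4 deduces Theorems \ref{thm A} and \ref{thm B}, and ends with the cases that they leave out.

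\subsection{Notations and conventions}
Curves are smooth, connected and projective over $\C$. An exponent in a list denotes repetition. We write $\cQ(\mu)$ for the stratum of holomorphic quadratic differentials with zeros of orders $\mu$. All strata are regarded as orbifolds. Labelling the zeros gives a finite cover, so it does not affect our results.

For a prime $p$, a space is \emph{$p$-acyclic} if it has the $\F_p$-homology of a point; in particular it is non-empty and path connected. We put $\Lambda=\Z+\Z\sqrt{-1}$ and denote the upper half-plane by $\HH$.

\section{The family \texorpdfstring{$\omega(q,m)$}{omega(q,m)}}

Our examples are cyclic covers of an elliptic curve. Let $m=(m_1,\dots,m_n)$ be a list of non-zero integers with sum zero. We call $m$ \emph{admissible} if every partition of $\{1,\dots,n\}$ into blocks $I$ with $\sum_{i\in I}m_i=0$ has at most $n-4$ blocks. Taking a single block shows that this forces $n\geq5$.

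\begin{lemma}\label{lem:admissible}
The list $m$ is admissible in each of the following cases:
\begin{enumerate}
\item $n\geq7$;
\item $n=6$, and the entries cannot be grouped into three pairs with sum zero;
\item $n\geq5$, and exactly one entry is positive.
\end{enumerate}
\end{lemma}
\begin{proof}
A block with sum zero has at least two elements, which gives (1) and (2). It also contains a positive entry, which gives (3).
\end{proof}

Fix an admissible $m$, let $d=\gcd(m_1,\dots,m_n)$, and put $V=\C^n/\C(1,\dots,1)$. The linear form $\varphi(z)=\sum_i(m_i/d)z_i$ is well defined on $V$. We set
\[
L=\ker\varphi,\qquad P=\{z\in V\mid z_i\neq z_j\text{ for }i\neq j\},\qquad Y=P\cap L,
\]
\[
Y_0=\{z\in Y\mid |z_i-z_j|<1\text{ for all }i,j\}.
\]
The hyperplane $L$ is none of the hyperplanes $z_i=z_j$, so $Y$ is non-empty. By rescaling, the inclusion $Y_0\subset Y$ is a homotopy equivalence.

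Choose $z\in Y_0$, and let $x_1,\dots,x_n$ be the images of $z_1,\dots,z_n$ in $E=\C/\Lambda$. These points are distinct, and by Abel's theorem
\begin{equation}\label{eq:principal}
\text{the divisor }\sum_i(m_i/d)\,x_i\text{ is principal.}
\end{equation}
In particular, there is a meromorphic function $f$ on $E$ with divisor $\sum_im_ix_i$.

Now let $q>1$ be a power of a prime $p$. Assume that $m_i>-q$ for all $i$ and that some $m_i$ is prime to $p$. Let $\pi:C\to E$ be the smooth model of the cover $w^q=f$. It is connected, being totally ramified over some $x_i$. With $u$ the coordinate on $\C$, we define
\[\omega(q,m)=w\,\pi^*du.\]
The choices of $z$ and $f$ will play no role.

\begin{lemma}\label{lem:orders}
Put $e_i=\gcd(m_i,q)$. The form $\omega(q,m)$ is holomorphic. It has order $(m_i+q)/e_i-1$ at each of the $e_i$ points over $x_i$, and no other zeros. Its divisor $D$ is invariant under the deck group. If $R$ is the ramification divisor of $\pi$, then $\pi_*(D-R)=\sum_im_ix_i$.
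\end{lemma}
\begin{proof}
At a point over $x_i$ the ramification index is $q/e_i$, so $w$ has order $m_i/e_i$ and $\pi^*du$ has order $q/e_i-1$. The integer $(m_i+q)/e_i$ is positive by assumption. Elsewhere both factors have order zero. Deck transformations multiply $w$ by roots of unity, and $D-R$ is the divisor of $w$.
\end{proof}

Note that every $x_i$ is a branch point or the image of a zero. The following entries will be used most often.
\begin{equation}\label{eq:table}
\begin{array}{l|c|c}
\text{zeros over }x_i & m_i\text{ for }q=2 & m_i\text{ for }q=4\\ \hline
\text{none} & -1 & -3\text{ or }-2\\
\text{one, of order }k & k-1\ \ (k\text{ even}) & k-3\ \ (k\text{ even})\\
\text{two, of order }k & 2k & 2k-2\ \ (k\text{ even})\\
\text{four, of order }k & & 4k
\end{array}
\end{equation}

\section{A criterion for non-asphericity}

We treat abelian and quadratic differentials together, as sections of $\ell K_C$ with $\ell=1$ or $\ell=2$. The goal of this section is the following criterion.

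\begin{theorem}\label{thm:criterion}
Let $\eta\neq0$ be a holomorphic section of $\ell K_C$ on a curve $C$ of genus $g\geq2$, with divisor $D$. Let $H$ be a finite $p$-group of automorphisms of $C$ which preserves $D$ and whose quotient $E=C/H$ has genus one. Let $R$ be the ramification divisor of $\pi:C\to E$, let $x_1,\dots,x_n$ be the points of $E$ which are branch points or images of zeros, and write
\[\pi_*(D-\ell R)=\sum_im_ix_i.\]
If $m$ is admissible and \eqref{eq:principal} holds, then the universal cover of the stratum component containing $(C,\eta)$ is not $p$-acyclic. In particular, this component is not aspherical.
\end{theorem}

By Lemma \ref{lem:orders}, the theorem applies to every $\omega(q,m)$.

\subsection{Fixed loci modulo \texorpdfstring{$p$}{p}}
We use Smith's theorem in the following form: if a finite $p$-group acts smoothly on a $p$-acyclic manifold, then its fixed locus is $p$-acyclic. The manifold need not be compact. Indeed, it has an equivariant triangulation \cite{Ill}, and \cite[Theorem VII.10.5]{Bro} applies to all finite-dimensional complexes.

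\begin{lemma}\label{lem:Smith}
Let a finite $p$-group $H$ act smoothly on a connected manifold $N$, fixing a point $o$. If the universal cover $\widetilde N$ is $p$-acyclic, then the component of $N^H$ containing $o$ has a $p$-acyclic covering space.
\end{lemma}
\begin{proof}
View $\widetilde N$ as the space of homotopy classes of paths starting at $o$. Then $H$ acts on $\widetilde N$, and the projection to $N$ is equivariant. By Smith's theorem, $\widetilde N^H$ is $p$-acyclic, and hence connected.

On the preimage of $N^H$, an element $h\in H$ and the identity are lifts of the same map. The set where they agree is therefore open and closed. Thus $\widetilde N^H$ is a connected component of this preimage, and it covers the component of $N^H$ containing $o$.
\end{proof}

\subsection{Hyperplane sections of the braid arrangement}
We keep the notation of Section 2, with $m$ admissible. The next lemma is an instance of a well-known principle, going back to Hattori \cite{Hat} and developed in \cite{PS}: a general section of an aspherical arrangement has the same fundamental group but too little homology.

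\begin{lemma}\label{lem:section}
The map $\pi_1(Y)\to\pi_1(P)$ is an isomorphism, and the universal cover $\widetilde Y$ is not $p$-acyclic for any prime $p$.
\end{lemma}
\begin{proof}
A \emph{flat} is an intersection of hyperplanes $z_i=z_j$ in $V$. Flats of codimension $c$ correspond to partitions of $\{1,\dots,n\}$ into $n-c$ blocks, and a flat lies in $L$ exactly when all its blocks have sum zero. So admissibility says that $L$ contains no flat of codimension at most $3$.

We have $\dim L=n-2\geq3$. Let $\Pi\subseteq L$ be a general linear subspace of dimension $3$. A flat of codimension $c\leq3$ meets $L$ in codimension $c$, so it meets $\Pi$ in dimension $3-c$. Any other flat lies in one of codimension $3$, so it meets $\Pi$ only in $0$. Hence the plane $\PP\Pi$ is transverse to all projectivized flats in $\PP V$. Being general, it is also transverse in $\PP L$ to their intersections with $\PP L$.

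Zariski's theorem states that the inclusion of a plane transverse to a Whitney stratification of a projective hypersurface induces an isomorphism between the fundamental groups of the complements; see \cite{HL} and \cite[Theorem 1.6.5]{Dim}. Using the function $z_1-z_2$, each of $P\cap\Pi$, $Y$ and $P$ is the product of $\C^*$ with its projectivization. Therefore $\pi_1(P\cap\Pi)$ maps isomorphically both to $\pi_1(Y)$ and to $\pi_1(P)$. This proves the first claim.

The space $P$ is aspherical \cite{FN}. If $\widetilde Y$ were $p$-acyclic, its chain complex would be a free resolution of $\F_p$ over $\F_p[\pi_1(P)]$, and so
\[H_{n-1}(Y;\F_p)\cong H_{n-1}(P;\F_p).\]
The right side has dimension $(n-1)!$ by \cite{Arn}. The left side is zero, since $Y$ is a smooth affine variety of dimension $n-2$. This is a contradiction.
\end{proof}

Points on an elliptic curve lead to the periodic arrangement complement
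\[U=\{z\in V\mid z_i-z_j\notin\Lambda\text{ for }i\neq j\}\subset P.\]
The space $U\cap L$ is connected, as the complement in $L$ of a locally finite union of complex hyperplanes. We pass from $Y$ to $U\cap L$ by the standard observation that a localization of an arrangement is a homotopy retract.

\begin{lemma}\label{lem:periodic}
Let $F$ be a connected covering space of $\HH\times(U\cap L)$ such that the map $\pi_1(F)\to\pi_1(U)$ is trivial. Then $F$ is not $p$-acyclic for any prime $p$.
\end{lemma}
\begin{proof}
We have inclusions $Y_0\subset U\cap L\subset Y$. Fix a point of $\HH$. Since the universal cover $\widetilde Y_0$ is simply connected, the map $\widetilde Y_0\to\HH\times(U\cap L)$ lifts to $F$.

The map $F\to Y\subset P$ factors through $U$, so it is trivial on $\pi_1$. By Lemma \ref{lem:section}, the map $F\to Y$ is already trivial on $\pi_1$, and it lifts to $\widetilde Y$. The composite
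\[\widetilde Y_0\longrightarrow F\longrightarrow\widetilde Y\]
covers the homotopy equivalence $Y_0\subset Y$, and is thus a homotopy equivalence. Hence $H_*(F;\F_p)$ surjects onto $H_*(\widetilde Y;\F_p)$, and Lemma \ref{lem:section} gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
The group $H$ fixes $\eta$ only up to scalars, so we first pass to the projectivized stratum. We then identify the fixed locus of $H$, and compare Lemmas \ref{lem:Smith} and \ref{lem:periodic}.

Write $D=\sum_{j=1}^sk_jy_j$. Let $\cT_{g,s}$ be the Teichm\"uller space of complex structures on the surface underlying $C$, with marked points $y_1,\dots,y_s$. Put
\[Z=\{C'\in\cT_{g,s}\mid D\sim\ell K_{C'}\},\]
and let $Z^*\to Z$ be the $\C^*$-bundle of differentials with divisor $D$. Period coordinates make $Z^*$, and hence $Z$, a complex manifold \cite{Vee}. The stratum is the orbifold quotient of $Z^*$ by the group of mapping classes preserving $D$. Let $N$ be the component of $Z$ containing the point $o$ given by $C$.

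\begin{lemma}\label{lem:projectivize}
The universal cover of the stratum component containing $(C,\eta)$ is homeomorphic to $\widetilde N\times\C$.
\end{lemma}
\begin{proof}
Taking the leading coefficient at $y_1$ identifies $Z^*$ with the set of non-zero vectors in the line bundle $(T^*_{y_1}C')^{\otimes(k_1+\ell)}$ over $Z$. This line bundle is defined on the whole contractible space $\cT_{g,s}$, so it is topologically trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Suppose that the conclusion fails. Then $\widetilde N$ is $p$-acyclic by Lemma \ref{lem:projectivize}. The group $H$ acts on $\cT_{g,s}$ through mapping classes which preserve $D$. It preserves $Z$ and fixes $o$, so it acts smoothly on $N$. Let $W$ be the component of $N^H$ containing $o$. By Lemma \ref{lem:Smith}, $W$ has a $p$-acyclic covering space $F$.

We next identify $W$. The fixed locus of a finite group in a Teichm\"uller space is the Teichm\"uller space of the quotient, with the branch points and the images of the marked points marked; see \cite{MH}. Thus pulling back complex structures along $\pi$ identifies $\cT_{1,n}$ with $\cT_{g,s}^H$. On this locus we have $K_{C'}\sim R$, so $Z^H$ is defined by $D-\ell R\sim0$. Let $W'\subset\cT_{1,n}$ be defined by $\sum_im_ix_i\sim0$. Push-forward preserves linear equivalence, so $Z^H\subseteq W'$. On the other hand,
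\[\pi^*\Big(\sum_im_ix_i\Big)=|H|\,(D-\ell R),\]
since $D$ and $R$ are invariant. Along $W'$, the class of $D-\ell R$ is therefore a continuously varying $|H|$-torsion point of the Jacobian. Its vanishing is an open and closed condition. Consequently, $W$ is a connected component of $W'$.

Let $T$ be the real torus $\C/\Lambda$, and let $\operatorname{Conf}_n(T)$ be the space of ordered $n$-tuples of distinct points of $T$. The half-plane $\HH$ parametrizes the translation-invariant complex structures on the oriented torus $T$. So $\HH\times(\operatorname{Conf}_n(T)/T)$ parametrizes $n$-pointed curves of genus one with an oriented basis of $H_1$, and its universal cover is $\cT_{1,n}$. As $U$ covers $\operatorname{Conf}_n(T)/T$, we obtain a covering map
\[\rho:\cT_{1,n}\longrightarrow\HH\times U.\]
By Abel's theorem, $W'$ is the preimage under $\rho$ of the locus $\varphi(z)\in d^{-1}\Lambda$. Hence $\varphi$ is constant on $\rho(W)$, and by \eqref{eq:principal} its value lies in $\Lambda$. The integers $m_i/d$ have no common factor. After translating the coordinates $z_i$ by suitable elements of $\Lambda$, we may therefore assume that this value is $0$.

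Now $W$ is a component of $\rho^{-1}(\HH\times(U\cap L))$, so $F$ is a connected covering space of $\HH\times(U\cap L)$. The map $F\to U$ factors through $\cT_{1,n}$ and is thus trivial on $\pi_1$. This contradicts Lemma \ref{lem:periodic}.
\end{proof}

\begin{corollary}\label{cor:torsion}
Under the hypotheses of Theorem \ref{thm:criterion}, infinitely many homotopy groups of the component contain an element of order $p$.
\end{corollary}
\begin{proof}
By \cite[Theorem 1]{MN}, this holds for every simply connected finite-dimensional complex which is not $p$-acyclic.
\end{proof}

\section{Non-aspherical components}

It remains to locate our differentials among the components of strata. We recall the classification of \cite[Theorem 1]{KZ2} for $g\geq4$. Each of $\cH(2g-2)$ and $\cH(g-1,g-1)$ has one hyperelliptic component. Apart from these, $\cH(\mu)$ has one component if some part of $\mu$ is odd. It has two if all parts are even, and they are distinguished by the Arf invariant, that is, the parity of the spin structure.

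\subsection{The principal strata}
\begin{proof}[Proof of Theorem \ref{thm A}]
Both strata are Zariski open in vector bundles over the moduli space of curves, so they are connected.

For abelian differentials, take $m=(2^{g-1},(-1)^{2g-2})$. This list is admissible by Lemma \ref{lem:admissible}(2) if $g=3$, and by Lemma \ref{lem:admissible}(1) if $g\geq4$. By \eqref{eq:table}, the form $\omega(2,m)$ has exactly $2g-2$ zeros, all simple. Theorem \ref{thm:criterion} applies.

For quadratic differentials, take $m=(1^{2g-2},(-1)^{2g-2})$, which has at least $8$ entries. Choose $x_i$ and $f$ as in Section 2. Let $\pi:C\to E$ be a double cover branched exactly at the $2g-2$ poles of $f$. Then $C$ has genus $g$, and $\eta=\pi^*(f\,du^2)$ is holomorphic with $4g-4$ simple zeros. Here $D-2R$ is the divisor of $\pi^*f$, so $\pi_*(D-2R)=\sum_i2m_ix_i$. The list $2m$ is admissible and satisfies \eqref{eq:principal}, and Theorem \ref{thm:criterion} applies again.
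\end{proof}

\subsection{Balanced partitions}\label{subsec:balanced}
Let $\mu$ be a balanced partition of $2g-2$. Divide its parts into $t$ pairs of equal parts and $a$ single parts, in such a way that all single parts are even. Form a list $m$ with an entry $2k$ for each pair $(k,k)$, an entry $k-1$ for each single part $k$, and $2g-2-a$ entries $-1$.

This list has $2g-2+t$ entries and sum zero. Some entry is $-1$, as $a\leq g-1$. Whenever $m$ is admissible, \eqref{eq:table} shows that $\omega(2,m)$ lies in $\cH(\mu)$. The deck involution has $2g-2$ fixed points, and the zeros which it fixes are those given by the single parts.

\begin{proof}[Proof of Theorem \ref{thm B}(1)]
By Theorem \ref{thm:criterion}, we only need an admissible list of the above kind. If $g\geq5$, any choice has at least $8$ entries. If $g=4$ and $\mu$ has a repeated part, take $t\geq1$ to get at least $7$ entries. The remaining partitions are $(6)$ and $(4,2)$. They give $(5,(-1)^5)$ and $(3,1,(-1)^4)$, which satisfy Lemma \ref{lem:admissible}(2).
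\end{proof}

\subsection{A family of fourfold covers}
Suppose now that all parts of $\mu$ are even. There are two non-hyperelliptic components, and we use $q=4$ to reach the second one.

For each $k$, divide the parts equal to $k$ into quadruples, at most one pair, and at most one single part. Let $t$ and $a$ be the total numbers of pairs and of single parts. The single parts are distinct positive even numbers, and so are the values of the pairs. Hence
\begin{equation}\label{eq:genus bound}
g-1\geq\tfrac12a(a+1)+t(t+1).
\end{equation}
Let $A$ be the least integer with $A\geq a$ and $A\equiv2\pmod4$, and put $B=g-1-\frac32A$.

\begin{lemma}\label{lem:fourfold}
Assume that $g\geq11$, or that $g\geq7$ and $\mu=(2g-2)$. Then $\cH(\mu)$ contains a form $\omega(4,m')$ with $m'$ admissible, for which the involution $w\mapsto-w$ has $2g-2-2A$ fixed points. The zeros fixed by this involution are those given by the single parts and the pairs.
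\end{lemma}
\begin{proof}
First let $g\geq11$. We claim that $B\geq t$ and $A+B\geq7$.

If $A=2$, then $B=g-4\geq7$, and \eqref{eq:genus bound} gives $B\geq t^2+t-3$. If $A=6$, then $B=g-10\geq1$ and $a\geq3$, so \eqref{eq:genus bound} again gives $B\geq t^2+t-3$. In both cases the claim follows by considering $t\leq1$ and $t\geq2$ separately. If $A\geq10$, then $a\geq7$ and $A\leq a+3$, so $B\geq\frac12(a^2-2a-9)+t\geq t$. This proves the claim.

Let $m'$ have an entry $k-3$ for each single part $k$, an entry $2k-2$ for each pair $(k,k)$, and an entry $4k$ for each quadruple $(k,k,k,k)$. Add $A-a$ entries $-3$ and $B-t$ entries $-2$. The sum of the entries is $2g-2-3A-2B=0$. There are at least $A+B\geq7$ of them, so $m'$ is admissible.

If $g\geq7$ and $\mu=(2g-2)$, the same recipe gives $m'=(2g-5,-3,(-2)^{g-4})$. This is admissible by Lemma \ref{lem:admissible}(3).

In either case $\omega(4,m')$ lies in $\cH(\mu)$ by \eqref{eq:table}. The involution fixes the point over each of the $A$ odd entries, and the two points over each of the $B$ entries congruent to $2$ modulo $4$. It fixes nothing else, and $A+2B=2g-2-2A$.
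\end{proof}

\subsection{The Arf invariant}
We use a formula of Lanneau \cite{Lan}. Let $\psi$ be a quadratic differential with at most simple poles which is not a square and has no singularity of order $2$ modulo $4$. Let $n_+$ and $n_-$ count its singularities of order $1$ and $-1$ modulo $4$. Then the square root of $\psi$, on the canonical double cover, has Arf invariant $(n_+-n_-)/4$ modulo $2$. This fraction is an integer, because the orders of $\psi$ add up to a multiple of $4$.

\begin{lemma}\label{lem:Arf}
Let $\omega$ be an abelian differential with zeros of even order, and let $\iota$ be an involution with $\iota^*\omega=-\omega$. Suppose that $\iota$ has $r$ fixed points, of which $r_2$ are zeros of order $2$ modulo $4$. Then
\[\operatorname{Arf}(\omega)\equiv\frac{2r_2-r}{4}\pmod2.\]
\end{lemma}
\begin{proof}
The square $\omega^2$ descends to a quadratic differential $\psi$ on the quotient by $\iota$. Two exchanged zeros of order $k$ give a zero of $\psi$ of order $2k$, which is divisible by $4$. A fixed point at which $\omega$ has order $k\geq0$ gives a singularity of order $k-1$. So $n_+=r_2$ and $n_-=r-r_2$.
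\end{proof}

\begin{proof}[Proof of Theorem \ref{thm B}(2)]
Hyperelliptic components are aspherical. If $\mu$ has an odd part, there is only one other component, and it is not aspherical by part (1).

Suppose that all parts are even, and take $\omega(4,m')$ from Lemma \ref{lem:fourfold}. Apply also the construction of Subsection \ref{subsec:balanced}, treating each quadruple as two pairs and all remaining parts as single. Since $g\geq7$, this gives an admissible list $m$. The involutions $w\mapsto-w$ for $\omega(2,m)$ and for $\omega(4,m')$ fix zeros of the same orders, so they have the same value of $r_2$. They have $2g-2$ and $2g-2-2A$ fixed points, respectively. By Lemma \ref{lem:Arf}, the two Arf invariants differ by $A/2$, which is odd.

The two forms therefore lie in different components, and neither component is aspherical by Theorem \ref{thm:criterion}. These must be the two non-hyperelliptic components.
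\end{proof}

All groups used above are $2$-groups. So, by Corollary \ref{cor:torsion}, the non-aspherical components found in these proofs have $2$-torsion in infinitely many homotopy groups.

\subsection{Remarks on the remaining cases}
Genus $3$ contains a second counterexample.

\begin{proposition}
The component $\cH^{\mathrm{odd}}(2,2)$ is not aspherical.
\end{proposition}
\begin{proof}
The list $m=(4,(-1)^4)$ satisfies Lemma \ref{lem:admissible}(3), and $\omega(2,m)$ lies in $\cH(2,2)$. Its Arf invariant is odd, by Lemma \ref{lem:Arf} with $r=4$ and $r_2=0$. Now apply Theorem \ref{thm:criterion}.
\end{proof}

\begin{remark}
Admissibility cannot be dropped from Theorem \ref{thm:criterion}. For the inadmissible list $(3,(-1)^3)$, the double cover construction lands in $\cH^{\mathrm{odd}}(4)$, which is aspherical \cite{LM}.
\end{remark}

Odd primes give access to some unbalanced partitions.

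\begin{proposition}
Let $g\geq8$, and let $\mu=(k_1,\dots,k_s)$ be a partition of $2g-2$ with $s\leq g-1$ and no part congruent to $2$ modulo $3$. Then $\cH(\mu)$ has a component which is not aspherical.
\end{proposition}
\begin{proof}
The list $m=(k_1-2,\dots,k_s-2,(-2)^{g-1-s})$ has sum zero. It has $g-1\geq7$ entries, all prime to $3$ and greater than $-3$. By Lemma \ref{lem:orders}, the form $\omega(3,m)$ lies in $\cH(\mu)$, and Theorem \ref{thm:criterion} applies.
\end{proof}

We do not obtain a complete list of the aspherical components. Our criterion needs a symmetry with quotient of genus one, and it says nothing about a component in which no differential has such a symmetry.

\end{document}
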